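\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[margin=.95in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{enumitem}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\title{The computational threshold for sampling colourings of expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On graphs of maximum degree $d$, NP-hardness results for sampling proper $q$-colourings start just below $q=d$. On the random graph $G(n,d/n)$, Galanis and Zhang recently showed that $d/\log d$ colours are enough. Their analysis averages over the graph, and it does not tell us on which particular graphs sampling is easy.

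We locate the threshold for spectral expanders. Consider $d$-regular graphs whose nontrivial eigenvalues are at most $\lambda$ in absolute value, where $d/\lambda$ is large, and put $q^*=d/\log(d/\lambda)$. For $q\ge(1+\eta)q^*$, we sample a nearly uniform $q$-colouring of \emph{every} such graph in $\widetilde O(n^{3/2})$ steps, and we give an FPRAS for the number of colourings. No girth assumption is needed. Previous algorithms for this class required more than $d$ colours. For $d/\log d\le q\le(1-\eta)q^*$ and $\lambda\ge3\sqrt d$, both sampling and approximate counting are intractable unless $\mathrm{NP}=\mathrm{RP}$. In particular, the threshold for $\lambda=3\sqrt d$ is $(2+o(1))d/\log d$, twice the non-reconstruction threshold.

The algorithm anneals a Markov chain on partial colourings. We analyse it with a Bochner identity, whose diagonal term is too small at vertices with few available colours. We pay for these vertices with the second-order term of the identity, and we exclude metastable states by a continuity argument for the spectrum. The hardness proof shows that, as soon as the algorithm's condition fails, a small subgraph can take over part of the palette.
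\end{abstract}

\section{Introduction}

How many colours are needed to sample a proper colouring of a sparse graph efficiently? The answers known for worst-case and for random inputs are far apart. For graphs of maximum degree $d$, the conjectured threshold is the tree uniqueness threshold $q=d+1$, and Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV} proved hardness for even $q<d$. For the random graph $G(n,d/n)$ with $d$ large, Galanis and Zhang~\cite{GZ} recently gave a polynomial-time sampler for all $q\ge d/\log d$. To leading order, this is both the non-reconstruction threshold~\cite{Sly09} and the number of colours used by the best search algorithms.

It is natural to ask which property of a random graph accounts for the difference. The proof in~\cite{GZ} uses the randomness of the input at every step, since each inserted edge must be uniform given the earlier ones. It gives no guarantee for an explicit graph, such as a Ramanujan graph, or for a random graph that an adversary has modified slightly. Large girth cannot be the whole explanation, because the hard instances in~\cite{GSV} are built from locally tree-like gadgets.

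The standard deterministic substitute for randomness is spectral expansion. An \emph{$(n,d,\lambda)$-graph} is a simple $d$-regular graph on $n$ vertices whose adjacency eigenvalues, apart from one copy of $d$, lie in $[-\lambda,\lambda]$. This property can be checked in polynomial time. Alon, Krivelevich and Sudakov~\cite{AKS} showed that sparse graphs of this kind can be coloured with $O(d/\log(d/\lambda))$ colours, and a counting argument of Hurley and Pirot~\cite{HP21} gives the leading constant $1$. For sampling, however, the best bound that we know of is $q\ge d+O(\lambda)$, which follows from an identity of Haqi~\cite{Haqi} (see also~\cite{Schiller}).

We show that sampling is possible down to the Hurley--Pirot bound, and that it is NP-hard immediately below it. Write $Z_G$ for the number of proper $q$-colourings of $G$ and $\mu_G$ for the uniform distribution on them. An \emph{$\varepsilon$-sample} is a random output, possibly a failure symbol, whose law is within total variation distance $\varepsilon$ of $\mu_G$. The parameters $d,q,\lambda$ are fixed, and $n$ is large.

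\begin{theorem}\label{th:alg}
For every $\eta\in(0,1)$ there is $r_0$ such that the following holds whenever $\sqrt d\le\lambda\le d/r_0$ and
\[
 q\ge(1+\eta)\frac{d}{\log(d/\lambda)}.
\]
There are $c_0>0$ and a randomised algorithm which, given any $(n,d,\lambda)$-graph $G$ with $n$ sufficiently large and any $\varepsilon\in[\e^{-c_0n},1/2]$, returns an $\varepsilon$-sample from $\mu_G$ using $O(n^{3/2}\log^2(n/\varepsilon))$ single-vertex updates. There is also an FPRAS for $Z_G$ on $(n,d,\lambda)$-graphs.
\end{theorem}

\begin{theorem}\label{th:hard}
For every $\eta\in(0,1)$ there is $r_0$ such that the following holds whenever $3\sqrt d\le\lambda\le d/r_0$ and
\[
 \frac d{\log d}\le q\le(1-\eta)\frac{d}{\log(d/\lambda)}.
\]
There is $c_0>0$ such that, unless $\mathrm{NP}=\mathrm{RP}$, no randomised polynomial-time algorithm can do either of the following on all $q$-colourable $(n,d,\lambda)$-graphs $G$: return a $\frac12$-sample from $\mu_G$, or approximate $Z_G$ within a factor $\e^{c_0n}$.
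\end{theorem}

Theorem~\ref{th:alg} is proved in Section~\ref{sec:alg}, and Theorem~\ref{th:hard} in Section~\ref{sec:hard}.

\begin{remark}
For large $d$, Theorem~\ref{th:alg} applies to every non-bipartite Ramanujan graph once $q\ge(2+\eta)d/\log d$. By Friedman's theorem~\cite{Friedman}, it applies in the same range to a random regular graph, even after an adversary has rewired $\sqrt d$ edges at every vertex. It does not improve the number of colours in~\cite{GZ} for random inputs. Indeed, Theorem~\ref{th:hard} shows that the condition $\lambda\le3\sqrt d$ does not suffice for sampling between $d/\log d$ and $(2-\eta)d/\log d$.
\end{remark}

\begin{remark}\label{rem:glauber}
In the range of Theorem~\ref{th:alg}, the solution space of an expander is never shattered. All but an exponentially small fraction of the colourings are connected by single-vertex recolourings, and the usual Glauber dynamics satisfies a Poincar\'e inequality with constant $O(n)$ up to an exponentially small error. See the end of Section~\ref{sec:alg}.
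\end{remark}

\subsection{Further related work and our approach}

\paragraph{Sampling with more than $d$ colours.}
For general graphs, the condition $q>2d$ of Jerrum~\cite{Jerrum} was weakened in~\cite{Vigoda,CV}, and recently to $q\ge(1+1/\e+o(1))d$ by Yang~\cite{Yang}. The bound $(1+o(1))d$ is known for graphs of girth five~\cite{CL}, and for Glauber dynamics on $G(n,d/n)$~\cite{LY,Schiller}.

\paragraph{Spectral conditions.}
Hayes, Vera and Vigoda~\cite{HVV} went below $d$ colours for planar graphs and for other graphs whose \emph{largest} eigenvalue is much smaller than the maximum degree. This excludes regular graphs. Polymer methods~\cite{JKP} treat bipartite expanders with very few colours. Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ} discovered that the \emph{smallest} eigenvalue controls the hard-core model beyond uniqueness. G\"obel et al.~\cite{GJMPPS} reproved this using the discrete Bochner method of~\cite{BCDP}, and Haqi~\cite{Haqi} gave the corresponding identity for colourings. Our Lemma~\ref{lem:bochner} is a weighted version of his identity. Its direct application requires every vertex to have $\Omega(\lambda)$ available colours in every colouring, which is why it stops above $d$.

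\paragraph{Colourings of locally sparse graphs.}
Molloy~\cite{Molloy} coloured triangle-free graphs with $(1+o(1))d/\log d$ colours by resampling neighbourhoods. Hurley and Pirot~\cite{HP21,HP23} combined this idea with Rosenfeld's counting method~\cite{Rosenfeld} to study uniform colourings of locally sparse graphs. Lemmas~\ref{lem:few} and~\ref{lem:star} adapt their arguments. Such estimates describe typical colourings, but by themselves they do not bound mixing times.

\paragraph{Overview of our approach.}
We allow vertices to be blank, and we gradually reduce the weight of a blank. The use of weak Poincar\'e inequalities to justify annealing follows Huang, Mohanty, Rajaraman and Wu~\cite{HMRW}. The new steps are in the proof of the inequality: Lemma~\ref{lem:hardy} handles vertices with few available colours, and Lemma~\ref{lem:second} rules out metastable states. For hardness, we attach a blow-up of a $3$-colouring instance to a random regular graph. Hiding structure without disturbing the spectrum is a familiar theme in planted problems~\cite{DF,BBKMW}. Here the hidden structure is a worst-case instance, and the task is to find the exact number of colours at which it affects $\mu_G$.

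\subsection{Notation}

Throughout, $G=(V,E)$ is an $(n,d,\lambda)$-graph with adjacency matrix $A$, and $N(v)$ is the set of neighbours of $v$. We use two standard consequences of the eigenvalue bound. For all $z\in\mathbb R^V$ and all nonempty $S\subseteq V$,
\begin{equation}\label{eq:exp}
 z^{\mathsf T}Az\ge-\lambda\|z\|_2^2,
 \qquad
 G[S]\text{ has average degree at most }\lambda+d|S|/n.
\end{equation}
Logarithms are natural. We put $r=d/\lambda$ and $T=\log r$. Since $\lambda\ge\sqrt d$, we have $d\ge r^2$. We always assume that $r$ is large in terms of $\eta$, and that $n$ is large in terms of $d,q,\lambda$. The symbol $o_r(1)$ denotes a quantity that tends to zero as $r\to\infty$, uniformly over the admissible $d,q$. Other asymptotic notation refers to $n\to\infty$, with constants depending on $d,q,\lambda,\eta$. For functions on a probability space, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the $L^2$ inner product and norm.

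\subsection{Key proof ideas}

\paragraph{Where the threshold comes from.}
A vertex whose neighbours have independent uniform colours has about $q\e^{-d/q}$ colours available. This quantity is much larger than $\lambda$ in Theorem~\ref{th:alg}, and much smaller than $\lambda$ in Theorem~\ref{th:hard}.

\paragraph{Starved vertices.}
The Bochner identity expresses the square of the generator as a sum of three terms. The first is proportional to the number of available colours, the second is a quadratic form in $A$, and the third is a sum of squared second differences. The first term dominates the second, except at \emph{starved} vertices, which have few available colours. A typical colouring can have linearly many of these.

The third term is the Dirichlet form of the gradient. If the gradient is concentrated on a rare event from which the chain escapes quickly, then this term is large. Resampling the neighbourhood of a starved vertex almost always cures it, provided that most of its neighbours are not starved themselves. By expansion, this proviso holds for half of the vertices in any starved cluster that is not too large. We deduce the desired inequality for all functions supported on the set $U$ of configurations with a small fraction of starved vertices.

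\paragraph{Excluding metastability.}
Some such restriction is necessary, since an expander may have frozen colourings. With the restriction, the identity only shows that the generator killed outside $U$ has a hole in its spectrum. There could still be many tiny eigenvalues, one for each metastable state. But the hole is present for every value of the blank weight, and eigenvalues move continuously. When blanks are cheap there is at most one eigenvalue below the hole, so the same is true for all smaller weights.

\paragraph{Hardness.}
Attach a graph $H$ with $m\approx\lambda n/d$ vertices to a random graph. Removing one colour from the random part costs entropy about $m/\lambda$, up to factors of $d/q$. Reserving about $\lambda$ colours for $H$ therefore costs $O(m)$. In return, each vertex of $H$ has about $\lambda$ choices in place of $q\e^{-d/q}$. Below the threshold this trade is favourable, and its value depends on the independent sets of $H$.

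\section{The algorithm and proof of Theorem~\ref{th:alg}}\label{sec:alg}

In Sections~\ref{sec:alg}--\ref{sec:starved} we assume the hypotheses of Theorem~\ref{th:alg}.

\subsection{The chain on partial colourings}

A \emph{partial colouring} is a map $\sigma:V\to\{0,1,\dots,q\}$ in which no two adjacent vertices have the same nonzero value. Vertices with value $0$ are \emph{blank}, and $B(\sigma)$ is their number. For $w>0$, let
\[
 \pi_w(\sigma)=w^{B(\sigma)}/Z(w),\qquad Z(w)=\sum_\sigma w^{B(\sigma)}.
\]
Conditioning $\pi_w$ on $B=0$ gives $\mu_G$.

The chain $P_w$ picks a uniform vertex. It proposes the value $0$ with probability $w/(q+w)$ and each colour with probability $1/(q+w)$, and it accepts if the result is a partial colouring. Given the other vertices, the update at a vertex is a mixture of the identity and a heat-bath update. Hence $P_w$ is reversible for $\pi_w$ and has its spectrum in $[0,1]$. The following lemma is our main estimate. It is proved in Section~\ref{sec:poincare}.

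\begin{lemma}\label{lem:main}
There are $C,c>0$ such that, for all sufficiently large $n$ and all $w>0$,
\begin{enumerate}[label=(\roman*)]
\item $\Var_{\pi_w}(f)\le Cn\langle f,(I-P_w)f\rangle+\e^{-cn}\|f\|_\infty^2$ for every function $f$;
\item $\pi_w(B>0)\le wn$.
\end{enumerate}
\end{lemma}

\subsection{The full sampler and proof of the theorem}

\begin{algorithm}\label{alg}
Let $w_i=(3qn/\varepsilon)\,\e^{-i/\sqrt n}$, and let $k$ be the first index with $w_k\le\varepsilon/(3n)$. Start with every vertex blank. For $i=1,\dots,k$, run $P_{w_i}$ for $t=\lceil8Cn\log(n/\varepsilon)\rceil$ steps. Return the final state if it has no blanks, and report failure otherwise.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{th:alg}]
We have $k=O(\sqrt n\log(n/\varepsilon))$, which gives the stated number of updates. Since $Z(w_0)\le(w_0+q)^n$, the initial state has $\pi_{w_0}$-probability at least $1-\varepsilon/3$. By Lemma~\ref{lem:main}(ii), $G$ is $q$-colourable and $\pi_{w_k}$ is within distance $\varepsilon/3$ of $\mu_G$. It remains to bound the error of each stage.

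As $P_w$ has its spectrum in $[0,1]$, we have $\Var(P_wf)\le\Var(f)-\langle f,(I-P_w)f\rangle$. Iterating Lemma~\ref{lem:main}(i) gives
\begin{equation}\label{eq:decay}
 \Var_{\pi_w}(P_w^tf)\le\big(\e^{-t/(Cn)}+\e^{-cn}\big)\|f\|_\infty^2 .
\end{equation}
One step changes $B$ by at most one, so Lemma~\ref{lem:main}(i) also gives $\Var_{\pi_w}(B)\le Cn$. This variance is the second derivative of $\log Z(w)$ with respect to $\log w$. Therefore
\begin{equation}\label{eq:ratio}
 Z(w\e^{1/\sqrt n})\,Z(w\e^{-1/\sqrt n})\le\e^{C}Z(w)^2\qquad(w>0).
\end{equation}

Fix $i$, and let $h=\pi_{w_{i-1}}/\pi_{w_i}$. By~\eqref{eq:ratio}, the mean of $h$ under $\pi_{w_{i-1}}$ is at most $\e^C$. Put $R=(n/\varepsilon)^2$ and $h'=\min\{h,R\}$. Markov's inequality gives $\|h-h'\|_{L^1(\pi_{w_i})}\le\pi_{w_{i-1}}(h>R)\le\e^C/R$. If $\varepsilon\ge\e^{-cn/9}$, both exponentials in~\eqref{eq:decay} are at most $R^{-4}$, and so
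\[
 \|P_{w_i}^th-1\|_{L^1(\pi_{w_i})}\le2\e^C/R+\Var_{\pi_{w_i}}(P_{w_i}^th')^{1/2}=O(1/R).
\]
Thus stage $i$ maps $\pi_{w_{i-1}}$ to within distance $O(1/R)$ of $\pi_{w_i}$. Markov kernels contract total variation distance, so these errors add up to at most $O(k/R)\le\varepsilon/3$.

For counting, note that $w_0^n/Z(w_0)$ and $Z_G/Z(w_k)$ both lie in $[1-\varepsilon/3,1]$. The ratio $Z(w_i)/Z(w_{i-1})$ is the mean of $\e^{-B/\sqrt n}$ under $\pi_{w_{i-1}}$. By~\eqref{eq:ratio}, this variable has relative variance at most $\e^C$. The algorithm samples from each $\pi_{w_i}$, so the usual product of empirical means is an FPRAS. If the required sampling error is below $\e^{-cn/9}$, then exhaustive enumeration is polynomial in the inverse of the requested accuracy. We also use enumeration when $n$ is bounded.
\end{proof}

To justify Remark~\ref{rem:glauber}, extend a function on proper colourings by zero, and let $w\to0$ in Lemma~\ref{lem:main}(i). This gives the same inequality for the Metropolis Glauber dynamics on $\mu_G$. In particular, every union $S$ of components of the recolouring graph satisfies $\mu_G(S)(1-\mu_G(S))\le\e^{-cn}$. Hence one component has measure $1-O(\e^{-cn})$.

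\section{Proof of Lemma~\ref{lem:main}}\label{sec:poincare}

\subsection{The Bochner identity}

We need the identity for conditional measures as well as for $\pi_w$. An \emph{instance} consists of a set $W\subseteq V$ and lists $L_x\subseteq[q]$ for $x\in W$. Its states are the partial colourings of $G[W]$ with $\sigma_x\in L_x\cup\{0\}$, and its measure is proportional to $w^{B(\sigma)}$. The \emph{full instance} has $W=V$ and $L_x=[q]$.

Let $a_x(\sigma)$ be the number of colours in $L_x$ that appear on no neighbour of $x$. A \emph{move} at $\sigma$ is a pair $m=(x,c)$, with $c\ne\sigma_x$, such that giving $x$ the value $c$ produces a state $\sigma^m$. Its rate is $\omega_m=w$ if $c=0$, and $\omega_m=1$ otherwise. Write $\nabla_mf(\sigma)=f(\sigma^m)-f(\sigma)$, and set
\[
 \cL f=\sum_m\omega_m\nabla_mf,\qquad
 \Gamma_xf=\sum_{m\text{ at }x}\omega_m(\nabla_mf)^2,\qquad
 \Gamma f=\sum_x\Gamma_xf .
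\]
The generator $\cL$ is self-adjoint, with Dirichlet form $\cE(f)=\langle f,-\cL f\rangle=\frac12\E\Gamma f$. It is irreducible, because every vertex can be made blank. For the full instance, $-\cL=n(q+w)(I-P_w)$.

Two moves at distinct vertices are \emph{compatible} if performing both gives a state. Define
\[
 \cH(f)=\E\sum_{(m,m')\text{ compatible}}\omega_m\omega_{m'}(\nabla_{m'}\nabla_mf)^2,
\]
where the sum is over ordered pairs.

\begin{lemma}[cf.~\cite{Haqi}]\label{lem:bochner}
For every instance and every function $f$,
\begin{equation}\label{eq:bochner}
 \|\cL f\|^2\ge\sum_x\E\Big[\Big(\frac{a_x+w}2-\lambda\Big)\Gamma_xf\Big]+\frac14\cH(f).
\end{equation}
In particular, if $a_x+w\ge a>2\lambda$ for all vertices and all states, then $\Var(f)\le\cE(f)/(a-2\lambda)$.
\end{lemma}

\begin{proof}
Expand $(\cL f)^2$ as a sum over ordered pairs of moves.

Consider first the pairs at a single vertex $x$. Condition on the other vertices, and let $\mathsf v$ be the conditional variance of $f$. These pairs contribute $(a_x+w)^2\mathsf v$, while $\Gamma_xf$ has conditional mean $2(a_x+w)\mathsf v$. Their total contribution is therefore $\frac12\E[(a_x+w)\Gamma_xf]$.

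Next, a compatible pair spans a square of four states. The probability of a corner times the rates of its two outgoing moves is the same at all four corners. Summed over the corners, the products of the two outgoing differences equal $(\nabla_{m'}\nabla_mf)^2$. So the compatible pairs contribute $\frac14\cH(f)$.

Finally, moves at distinct vertices are incompatible exactly when they give the same colour $c\in[q]$ to adjacent vertices. Let $z_c(x)=\nabla_{(x,c)}f$ if $(x,c)$ is a move, and $z_c(x)=0$ otherwise. By~\eqref{eq:exp}, these pairs contribute $\sum_c\E[z_c^{\mathsf T}Az_c]\ge-\lambda\E\Gamma f$. This proves~\eqref{eq:bochner}.

Under the additional hypothesis, $\|\cL f\|^2\ge(a-2\lambda)\cE(f)$. Hence every nonzero eigenvalue of $-\cL$ is at least $a-2\lambda$, and the variance bound follows from irreducibility.
\end{proof}

\subsection{Starved vertices}

We fix the parameters
\[
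 s=\frac d{T^2},\quad \beta=\frac1{8T^2},\quad D=2\lambda T^2,\quad
 \ell=\lambda T^3,\quad \bar a=\lambda r^{\eta/4},\quad \xi=\exp(-d^{\eta/4}).
\]

\begin{definition}
A vertex $v$ is \emph{starved} in a partial colouring $\sigma$ of $G$ if fewer than $\ell$ colours of $[q]$ are absent from $N(v)$. Let $M(\sigma)$ be the number of starved vertices, and let $U=\{\sigma:M(\sigma)\le\beta n\}$.
\end{definition}

The set $U$ does not depend on $w$, and a move changes $M$ by at most $d$. The next two lemmas are proved in Section~\ref{sec:starved}.

\begin{lemma}\label{lem:few}
Uniformly over $0<w\le\ell$, we have $\pi_w(U^c)\le\e^{-\Omega(n)}$, and $\pi_w(\sigma_v=0)\le w$ for every $v$.
\end{lemma}

For $v\in V$ and distinct $b,c\in\{0,\dots,q\}$, let $\nu_{v,b,c}$ be $\pi_w$ conditioned on the event that $\sigma_v=b$ and $(v,c)$ is a move. This is the measure of an instance on $V\setminus\{v\}$, in which $b$ and $c$ are deleted from the lists of the neighbours of $v$. Under this measure, $\Gamma$ refers to the moves of that instance. Starvation still refers to the whole partial colouring of $G$, with $\sigma_v=b$.

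\begin{lemma}\label{lem:hardy}
Let $w>0$.
\begin{enumerate}[label=(\roman*)]
\item In the full instance, if $g$ vanishes outside $\{\beta n/2\le M\le\beta n\}$, then $\cE(g)\ge\frac{\beta\ell}{64d}\,n\|g\|^2$.
\item If $\nu=\nu_{v,b,c}$ and $g$ vanishes outside $\{M\le2\beta n\}$, then
\[
 \E_\nu\big[\one\{v\text{ is starved}\}\,g^2\big]\le\frac12\E_\nu g^2+\frac1{16\lambda}\E_\nu\Gamma g .
\]
\end{enumerate}
\end{lemma}

Part (ii) compensates for the negative terms in~\eqref{eq:bochner}. For the rest of this section we work in the full instance.

\begin{lemma}\label{lem:curv}
If $f$ vanishes outside $U$, then $\|\cL f\|^2\ge2\lambda\,\cE(f)$.
\end{lemma}

\begin{proof}
The function $g=\nabla_{(v,c)}f$ vanishes unless $M\le\beta n+d$, so Lemma~\ref{lem:hardy}(ii) applies to it. The moves under $\nu_{v,b,c}$ are exactly those compatible with $(v,c)$. Multiply the resulting inequality by $\omega_{(v,c)}$ and by the probability of the conditioning event, and sum over $v,b,c$. This gives
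\[
 \sum_v\E[\one\{v\text{ is starved}\}\Gamma_vf]\le\frac12\E\Gamma f+\frac1{16\lambda}\cH(f).
\]
Since $\ell\ge8\lambda$, we have $a_v/2-\lambda\ge3\lambda-4\lambda\one\{v\text{ is starved}\}$. Substituting in~\eqref{eq:bochner} gives $\|\cL f\|^2\ge\lambda\E\Gamma f=2\lambda\cE(f)$.
\end{proof}

\subsection{The second eigenvalue of the killed chain}

Let $H_w$ be the operator $f\mapsto-\one_U\cL f$ on functions that vanish outside $U$. It is self-adjoint in $L^2(\pi_w)$, with quadratic form $\cE$. Let $E_1(w)\le E_2(w)\le\cdots$ be its eigenvalues.

\begin{lemma}\label{lem:second}
For all $0<w\le\ell$, we have $E_2(w)>\lambda$.
\end{lemma}

\begin{proof}
At $w=\ell$, Lemma~\ref{lem:bochner} shows that the second smallest eigenvalue of $-\cL$ is at least $\ell-2\lambda>\lambda$. By interlacing, $E_2(\ell)>\lambda$. The matrix of $H_w$ depends continuously on $w$, and so does $E_2(w)$. It therefore suffices to show that $\lambda$ is not an eigenvalue of $H_w$ for any $w\in(0,\ell]$.

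Suppose that $H_w\phi=\lambda\phi$ and $\|\phi\|=1$. We first show that $\phi$ is exponentially small near the boundary of $U$. Put $\phi_t=\phi\one\{M\ge t\}$ and $y(t)=\|\phi_t\|^2$. The quantity $R=n(q+\ell)$ bounds both the norm of $\cL$ and the total rate out of any state. We have
\[
 \cE(\phi_t)=\lambda y(t)+\langle\phi_t,\cL(\phi-\phi_t)\rangle .
\]
The last term is the sum of $\pi_w(\sigma)\omega_m\phi(\sigma)\phi(\sigma^m)$ over moves with $M(\sigma)\ge t>M(\sigma^m)$. Both ends of such a move satisfy $t-d\le M<t+d$. By reversibility and $2|ab|\le a^2+b^2$, the sum is at most $R\,(y(t-d)-y(t+d))$. For $t\ge\beta n/2$, Lemma~\ref{lem:hardy}(i) now gives
\[
 \Big(\frac{\beta\ell}{64d}\,n-\lambda\Big)y(t)\le R\big(y(t-d)-y(t+d)\big).
\]
As $y(t)\ge y(t+d)$, it follows that $y(t+d)\le\theta\,y(t-d)$ for some $\theta<1$ independent of $n$ and $w$. Iterating gives $y(\beta n-d)\le\e^{-\Omega(n)}$.

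On $U$ we have $\cL\phi=-\lambda\phi$, and outside $U$ we have $\cL\phi=\cL\phi_{\beta n-d}$. Hence
\[
 \|\cL\phi\|^2\le\lambda^2+R^2\e^{-\Omega(n)}<2\lambda^2=2\lambda\,\cE(\phi).
\]
This contradicts Lemma~\ref{lem:curv}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Part (ii) follows from Lemma~\ref{lem:few} if $w\le1$, and it is trivial otherwise. For part (i), take $C=(q+\ell)/\lambda$. If $w\ge\ell$, then Lemma~\ref{lem:bochner} gives $\Var(f)\le\cE(f)/(w-2\lambda)$. This suffices, since $(q+w)/(w-2\lambda)\le C$.

Let $w<\ell$, and normalise $\|f\|_\infty=1$. Since $\cE(|\phi|)\le\cE(\phi)$, the operator $H_w$ has a nonnegative eigenfunction $\psi$ for $E_1(w)$. Let $\alpha=\E[f\psi]/\E\psi\in[-1,1]$ and $g=(f-\alpha)\one_U$. Then $g$ is orthogonal to $\psi$, so $\lambda\|g\|^2\le\cE(g)$ by Lemma~\ref{lem:second}. Counting the moves between $U$ and $U^c$ from their ends in $U^c$, we get $\cE(g)\le\cE(f)+4n(q+\ell)\pi_w(U^c)$. Therefore
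\[
 \Var(f)\le\|g\|^2+4\pi_w(U^c)\le\cE(f)/\lambda+(4Cn+4)\,\pi_w(U^c).
\]
Lemma~\ref{lem:few} completes the proof.
\end{proof}

\section{Proofs of Lemmas~\ref{lem:few} and~\ref{lem:hardy}}\label{sec:starved}

\subsection{Resampling a neighbourhood}

\begin{lemma}\label{lem:star}
Consider an instance on a set $W$ of at most $d$ vertices, where $G[W]$ has maximum degree at most $D$ and every list has size at least $\ell/2+D$. Let $Q\subseteq[q]$ satisfy $|Q|\ge q-3s$, and let $Y$ be the number of colours of $Q$ that do not appear on $W$. Then, for every $w>0$ and every function $g$,
\[
 \Prb(Y<\bar a)\le\xi,\qquad \Var(g)\le\frac2\ell\,\E\Gamma g .
\]
\end{lemma}

\begin{proof}
Every vertex always has at least $\ell/2$ available colours, and $\ell/2-2\lambda\ge\ell/4$. So the variance bound follows from Lemma~\ref{lem:bochner}.

Enumerate $W$ as $x_1,\dots,x_k$, and put $p_{i,c}=\one\{c\in L_{x_i}\}/(|L_{x_i}|-D)$. Given all the other vertices, $x_i$ has colour $c$ with probability at most $p_{i,c}$. The same bound therefore holds given only $x_1,\dots,x_{i-1}$. It follows that
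\[
 Y_i=\sum_{c\in Q}\one\{c\notin\{\sigma_{x_1},\dots,\sigma_{x_i}\}\}\prod_{j>i}(1-p_{j,c})
\]
is a submartingale with $Y_k=Y$. Given the past, $Y_i$ lies in an interval of length one.

We have $p_{i,c}\le2/\ell$ and $\sum_cp_{i,c}\le1+4/T$. Also $|Q|\ge(1-3/T)q$ and $d/q\le T/(1+\eta)$. By Jensen's inequality,
\[
 Y_0\ge|Q|\exp\Big(-(1+o_r(1))\frac d{|Q|}\Big)\ge\frac{\lambda}{2T}\,r^{\eta/(1+\eta)-o_r(1)}\ge2\bar a .
\]
The Azuma--Hoeffding inequality gives $\Prb(Y<\bar a)\le\exp(-2\bar a^2/d)$. Finally, $\bar a^2/d=d\,r^{-2+\eta/2}\ge d^{\eta/4}$, because $r\le\sqrt d$.
\end{proof}

For a vertex $u$ and a partial colouring $\sigma$ of $G$, let $W_u(\sigma)$ be the set of $x\in N(u)$ such that
\[
 |N(x)\cap N(u)|\le D
 \quad\text{and at least $\ell$ colours are absent from }N(x)\setminus N(u).
\]
We record three facts about this set.
\begin{enumerate}[label=(W\arabic*)]
\item It is determined by the values of $\sigma$ outside $N(u)$.
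\item It contains all but at most $s$ of the neighbours of $u$ that are not starved. Indeed, $G[N(u)]$ has average degree at most $2\lambda$ by~\eqref{eq:exp}, so at most $2\lambda d/D=s$ of its vertices have degree above $D$.
\item If $W\subseteq W_u(\sigma)$, then fixing $\sigma$ outside $W$ leaves each $x\in W$ a list of at least $\ell-D\ge\ell/2+D+1$ colours. So Lemma~\ref{lem:star} applies, even if one further colour is forbidden.
\end{enumerate}

\subsection{Starved vertices are rare}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
For $S\subseteq V$, let $Z_S$ and $\pi_S$ be the partition function and the measure of the instance on $S$ with all lists equal to $[q]$. We regard its states as blank outside $S$. We prove by induction on $|S|$ that
\begin{equation}\label{eq:count}
 Z_{S\cup\{u\}}\ge(\bar a/3)\,Z_S\qquad(u\notin S).
\end{equation}
For $x\in S$, summing first over the value of $x$ and using the induction hypothesis gives
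\[
 \pi_S(x\text{ is starved})\le(\ell+w)Z_{S\setminus\{x\}}/Z_S\le p,\qquad p:=6\ell/\bar a .
\]
For large $r$ we have $p\le\beta/2\le s/(2d)$. So, with probability at least $1/2$, at most $s$ vertices of $N(u)\cap S$ are starved. By (W2), this implies $|(N(u)\cap S)\setminus W_u|\le2s$.

By (W1), the latter event is determined by the values outside $N(u)$. Condition on these values, and then on the values outside $W=W_u\cap S$. Apply Lemma~\ref{lem:star}, with $Q$ the set of colours absent from $N(u)\setminus W$. We find that the expected number of colours absent from $N(u)$ under $\pi_S$ is at least $\frac12(1-\xi)\bar a\ge\bar a/3$. This proves~\eqref{eq:count}.

In particular, $\pi_w(\sigma_v=0)=wZ_{V\setminus\{v\}}/Z_V\le w$. Moreover, if $I$ is an independent set, then
\[
 \pi_w(\text{all of $I$ is starved})\le(2\ell)^{|I|}Z_{V\setminus I}/Z_V\le p^{|I|}.
\]
Partition $V$ into independent sets $V_1,\dots,V_{d+1}$, and let $M_i$ count the starved vertices in $V_i$. Summing the last bound over $I\subseteq V_i$ gives $\E2^{M_i}\le\e^{p|V_i|}$. By H\"older's inequality, $\E2^{M/(d+1)}\le\e^{pn/(d+1)}$. Hence
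\[
 \pi_w(M>\beta n)\le\exp\Big(-\frac{(\beta\log2-p)n}{d+1}\Big)=\e^{-\Omega(n)}.\qedhere
\]
\end{proof}

\subsection{Starved clusters dissolve quickly}

\begin{proof}[Proof of Lemma~\ref{lem:hardy}]
Call $u$ \emph{curable} if it is starved and $|N(u)\setminus W_u|\le2s$. By (W2), a starved vertex with at most $s$ starved neighbours is curable. Suppose that $M\le2\beta n$, and let $K$ be a component of the subgraph induced by the starved vertices. By~\eqref{eq:exp}, its average degree is at most $\lambda+2\beta d\le s/2$. Consequently,
\begin{equation}\label{eq:half}
 \text{at least half of the vertices of $K$ are curable.}
\end{equation}

Let $\nu$ be either $\pi_w$ or $\nu_{v,b,c}$. We claim that, for every vertex $u$ and every event $F$ determined by the values outside $N(u)$,
\begin{equation}\label{eq:local}
 \E_\nu\big[\one_F\one\{u\text{ is curable}\}g^2\big]\le2\xi\,\E_\nu[\one_Fg^2]+\frac4\ell\sum_{x\in N(u)}\E_\nu\Gamma_xg .
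\end{equation}
Here $\Gamma_v=0$ if $\nu=\nu_{v,b,c}$. To prove this, condition on the values outside $N(u)$. We may assume that $F$ holds and $|N(u)\setminus W_u|\le2s$. Let $W=W_u$ if $\nu=\pi_w$, and $W=W_u\setminus\{v\}$ otherwise. Condition also on the values on $N(u)\setminus W$, and let $Q$ be the set of colours absent from it. By (W3), Lemma~\ref{lem:star} applies, and $u$ is starved with conditional probability at most $\xi$. Writing $\bar g$ for the conditional mean, the bound $g^2\le2\bar g^2+2(g-\bar g)^2$ now gives~\eqref{eq:local}.

\medskip\noindent\textbf{Part (i).}
Take $F$ to be the whole space, and sum~\eqref{eq:local} over $u$. By~\eqref{eq:half} and the assumption on the support of $g$,
\[
 \frac{\beta n}4\|g\|^2\le2\xi n\|g\|^2+\frac{8d}\ell\,\cE(g).
\]
Since $2\xi\le\beta/8$, this proves (i).

\medskip\noindent\textbf{Part (ii).}
Let $K(\sigma)$ be the starved component containing $v$, which is empty if $v$ is not starved. Let $F_u$ be the set of states $\sigma$ that agree outside $N(u)$ with some state $\sigma'$ for which $u\in K(\sigma')$. This event is determined by the values outside $N(u)$, and it contains $\{u\in K\}$.

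If $\sigma\in F_u$, then $u$ is within distance three of $K(\sigma)\cup\{v\}$. Indeed, suppose that $u$ and $v$ are at distance more than three. Follow a path from $v$ to $u$ that is starved in $\sigma'$, and stop at its first vertex at distance three from $u$. No vertex of this segment has a neighbour in $N(u)$, so the segment is also starved in $\sigma$. It follows that $\sum_u\one_{F_u}\le2d^3(|K|+1)$.

Sum~\eqref{eq:local} over $u$, with $F=F_u$. By~\eqref{eq:half},
\[
 \frac12\E_\nu[|K|g^2]\le4\xi d^3\,\E_\nu[(|K|+1)g^2]+\frac{4d}\ell\,\E_\nu\Gamma g .
\]
Since $4\xi d^3\le1/4$, we can absorb the term involving $|K|$ on the right. This gives
\begin{equation}\label{eq:cluster}
 \E_\nu[|K|g^2]\le\E_\nu g^2+\frac{16d}\ell\,\E_\nu\Gamma g .
\end{equation}
If $v$ is starved, then either it is curable or $|K|\ge s$. We bound the first case by~\eqref{eq:local} with $u=v$, and the second by~\eqref{eq:cluster}. Thus
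\[
 \E_\nu\big[\one\{v\text{ is starved}\}g^2\big]\le\Big(2\xi+\frac1s\Big)\E_\nu g^2+\frac{4+16T^2}{\lambda T^3}\,\E_\nu\Gamma g ,
\]
which implies (ii) for large $r$.
\end{proof}

\section{Proof of Theorem~\ref{th:hard}}\label{sec:hard}

We now assume the hypotheses of Theorem~\ref{th:hard}. Put $t=d/q$, so that $T/(1-\eta)\le t\le\log d$.

\subsection{The reduction}

We use the following known results. In (b) and (c) the degrees are fixed and at least three, the graphs are uniformly random simple graphs, and ``whp'' means with probability tending to one as the number of vertices grows.

\begin{enumerate}[label=(\alph*)]
\item There is $\gamma\in(0,1/2)$ for which it is NP-hard to distinguish $3$-colourable $5$-regular graphs from $5$-regular graphs in which every assignment of three colours leaves at least a $2\gamma$ fraction of the edges monochromatic~\cite{Petrank,FHKS}.
\item Whp, the nontrivial eigenvalues of a random $d_0$-regular graph are at most $2\sqrt{d_0-1}+o(1)$ in absolute value~\cite{Friedman}. Whp, the second singular value of the biadjacency matrix of a random $(d_1,b)$-biregular bipartite graph is at most $\sqrt{d_1-1}+\sqrt{b-1}+o(1)$~\cite{BDH}.
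\item Let $d_0<2(k-1)\log(k-1)$, and let $N$ be a multiple of $2k$. Whp, a random $d_0$-regular graph on $N$ vertices has at least $\exp(N\Phi(k)-o(N))$ proper $k$-colourings, where
\[
 \Phi(k)=\log k+\frac{d_0}2\log\Big(1-\frac1k\Big).
\]
Indeed, Kemkes, P\'erez-Gim\'enez and Wormald~\cite{KPW} verify the hypotheses of small subgraph conditioning for the number of balanced colourings, whose mean is $\exp(N\Phi(k)-o(N))$. By~\cite[Theorem~1]{Janson}, this number is whp at least $1/N$ times its mean.
\end{enumerate}

Given a graph $F_0$ as in (a), let $F$ be its Cartesian product with a triangle. Then $F$ is $7$-regular, and its independent sets correspond to partial $3$-colourings of $F_0$. Write $n_0=|V(F)|$ and $\alpha=(1-\gamma)/3$. In the \emph{yes} case, $F$ is $3$-colourable. In the \emph{no} case, every independent set of $F$ has size at most $\alpha n_0$.

Set
\[
 b=\lfloor\lambda/21\rfloor,\qquad d_0=d-b,\qquad d_1=d-7b,\qquad
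 \kappa=\frac{d_0d_1}{2q^2b},\qquad j=3\Big\lfloor\frac1{3\kappa}\Big\rfloor .
\]
Then $\kappa=(1+o_r(1))t^2/(2b)$. Since $t\le\log d$ and $b\ge\sqrt d/8$, we have
\begin{equation}\label{eq:j}
 \kappa=o_r(1),\qquad \kappa j=1-o_r(1),\qquad j/q=o_r(1).
\end{equation}
By taking disjoint copies of $F$, we may assume that $2(q-j)$ divides $n_0$. The graph $G$ has three parts.
\begin{enumerate}[label=\arabic*.]
\item The graph $H$ is obtained from $F$ by replacing each vertex with a \emph{block} of $b$ independent vertices, and each edge with a complete bipartite graph. It is $7b$-regular on $m=bn_0$ vertices.
\item The graph $X$ is a random $d_0$-regular graph on $N=d_1n_0$ further vertices.
\item Between $H$ and $X$ we place an independent random biregular graph, with degree $d_1$ on $H$ and degree $b$ on $X$.
\end{enumerate}
Thus $G$ is $d$-regular on $n=m+N$ vertices. The degrees are constants, so $G$ can be generated in polynomial time from the configuration model.

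Call a proper colouring \emph{flat} if each colour appears in at most $\alpha n_0$ blocks. The blocks containing a given colour form an independent set of $F$, so in the no case every proper colouring is flat. Put
\[
 \Theta=N\Phi(q)+m\log\frac1{3\e\kappa}.
\]

\begin{lemma}\label{lem:reduction}
The following hold whp.
\begin{enumerate}[label=(\roman*)]
\item $G$ is a $q$-colourable $(n,d,\lambda)$-graph.
\item If $F$ is $3$-colourable, then $Z_G\ge\exp(\Theta-\gamma m/8)$.
\item $G$ has at most $\exp(\Theta-3\gamma m/8)$ flat colourings.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:hard}]
By Lemma~\ref{lem:reduction}, an approximation to $Z_G$ within a factor $\e^{\gamma m/9}$ distinguishes the two cases whp, and $m/n$ is a positive constant. For sampling, note that in the yes case the flat colourings are whp an exponentially small fraction of all colourings. A $\frac12$-sample is then a proper colouring that is not flat with probability at least $\frac12-o(1)$. In the no case there is no such colouring. Either algorithm would thus give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
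\end{proof}

\begin{remark}
If $q\ge(1+\eta)d/\log d$, then \emph{finding} a colouring of these graphs is easy whp. Use eight colours on $H$, and a ninth on one vertex from each triangle of $X$; whp these triangles are far apart. Molloy's algorithm~\cite{Molloy} colours the rest.
\end{remark}

\subsection{Proof of Lemma~\ref{lem:reduction}}

\noindent\textbf{Part (i).}
The vectors that are constant on $X$ and constant on $H$ form an invariant subspace of $A$, with eigenvalues $d$ and $6b\le\lambda$. Let $z$ be orthogonal to this subspace, and let $x$ and $y$ be the Euclidean norms of its restrictions to $X$ and $H$. By (b), whp every such $z$ satisfies
\[
 |z^{\mathsf T}Az|\le2\sqrt d\,x^2+2.2\sqrt d\,xy+7b\,y^2\le\frac\lambda3\big(2x^2+2.2xy+y^2\big)\le\lambda(x^2+y^2).
\]
So $G$ is an $(n,d,\lambda)$-graph. Since $q\ge d/\log d$, \eqref{eq:j} shows that (c) applies with $k=q-j$. Thus $X$ is whp $(q-j)$-colourable. The remaining $j\ge8$ colours suffice for $H$.

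\medskip\noindent\textbf{Part (ii).}
Colour $X$ with $q-j$ colours. Split the other $j$ colours into three equal groups, and assign a group to each block according to a proper $3$-colouring of $F$. Every vertex of $H$ can choose freely from its group, so whp
\[
 \log Z_G\ge N\Phi(q-j)+m\log(j/3)-o(N).
\]
For $k\in[q-j,q]$, we have $\Phi'(k)=\frac1k+\frac{d_0}{2k(k-1)}=(1+o_r(1))\frac{d_0}{2q^2}$. Also $Nd_0/(2q^2)=m\kappa$. By~\eqref{eq:j}, it follows that $N\Phi(q-j)=N\Phi(q)-(1+o_r(1))m$, and that $\log(j/3)=\log\frac1{3\kappa}-o_r(1)$. This proves (ii).

\medskip\noindent\textbf{Part (iii).}
We bound the expected number of flat colourings in which colour $c$ occupies a fraction $x_c/q$ of $X$ and a fraction $h_c$ of $H$. There are $n^{O(1)}$ choices of $(x,h)$, so we fix one. Let
\[
 J=\{c:x_c\le\gamma/8\},\qquad
 \alpha_c=\begin{cases}\alpha,&c\in J,\\1,&c\notin J.\end{cases}
\]

We first count the flat colourings of $H$ with profile $h$. For each $c\in J$, choose the set of at most $\alpha n_0$ blocks in which $c$ is allowed. There are at most $2^{|J|n_0}\le\e^{m|J|/b}$ choices. Let $C_v$ be the set of colours then allowed at $v$, including all those outside $J$, and put $z_c=h_c/\alpha_c$. The average over $v$ of $\sum_{c\in C_v}z_c$ is at most $\sum_c\alpha_cz_c=1$. By the AM--GM inequality, $\prod_v\sum_{c\in C_v}z_c\le1$. Each allowed colouring with profile $h$ contributes $\prod_cz_c^{h_cm}$ to this product. Hence the number of flat colourings of $H$ with profile $h$ is at most
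\begin{equation}\label{eq:Hcount}
 \exp\Big(m\Big[\frac{|J|}b+\sum_ch_c\log\frac{\alpha_c}{h_c}\Big]\Big).
\end{equation}

There are at most $q^N$ assignments of colours to $X$. For a fixed assignment to $X$ and $H$, the probability that no random edge is monochromatic is at most
\begin{equation}\label{eq:prob}
 n^{O(1)}\Big(1-\sum_c\frac{x_c^2}{q^2}\Big)^{d_0N/2}\Big(1-\sum_c\frac{h_cx_c}q\Big)^{d_1m}.
\end{equation}
To see this, colour the ends of the edges independently according to the profiles. The colour counts are exactly right with probability $n^{-O(1)}$. Conditional on this, the colour pattern has the same law as in the configuration model. Conditioning on simplicity costs a further constant factor.

Note that $\sum_cx_c^2/q^2=1/q+\sum_c(1-x_c)^2/q^2$. Put $t_1=d_1/q=(1-o_r(1))t$. Multiply $q^N$, \eqref{eq:Hcount} and~\eqref{eq:prob}, and apply Jensen's inequality to the sum weighted by $h$. The expected number of flat colourings with the given profiles is then at most $n^{O(1)}\exp(N\Phi(q)+m\Psi)$, where
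\[
 \Psi=\log\Big(\sum_c\alpha_c\e^{-t_1x_c}\Big)-\kappa\sum_c(1-x_c)^2+\frac{|J|}b .
\]
We use $\log y\le\log y_*-1+y/y_*$ with $y_*=(1-\gamma/2)/(3\kappa)$. This gives
\[
 \Psi\le\log\frac1{3\e\kappa}-\frac\gamma2+\kappa\sum_c\psi_c,\qquad
 \psi_c=\frac{3\alpha_c\e^{-t_1x_c}}{1-\gamma/2}-(1-x_c)^2+\frac{\one\{c\in J\}}{b\kappa}.
\]
There are three cases.
\begin{itemize}
\item If $c\in J$, then $\psi_c\le(1-\gamma/2)-(1-\gamma/4)+3/t^2\le0$.
\item If $\gamma/8<x_c\le1-\eta/2$, then $\psi_c\le6\e^{-t_1\gamma/8}-\eta^2/4\le0$.
\item If $c\notin J$ and $x_c>1-\eta/2$, then $\psi_c\le6\e^{-(1-\eta/2)t_1}$.
\end{itemize}
Finally, $q\kappa\le td/(2b)\le11rt$, and the upper bound on $q$ says precisely that $r\le\e^{(1-\eta)t}$. Therefore
\[
 \kappa\sum_c\psi_c\le66\,t\exp\big((1-\eta)t-(1-\eta/2)t_1\big)=o_r(1).
\]
The expected number of flat colourings is thus at most $n^{O(1)}\exp(\Theta-(\gamma/2-o_r(1))m)$. Markov's inequality proves (iii). \qed

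\section{Extension to other classes of graphs}

Our results determine the threshold to first order as $d/\lambda\to\infty$. We have not determined it for a fixed ratio $d/\lambda$, and the hardness proof does not cover $2\sqrt{d-1}\le\lambda<3\sqrt d$.

The algorithm uses the two ends of the spectrum for different purposes. The smallest eigenvalue enters the Bochner identity. The second largest is used only to show that small sets are sparse. It would be interesting to know whether the same number of colours suffices for all triangle-free graphs with smallest eigenvalue at least $-\lambda$. Such graphs can have small frozen clusters, which single-vertex recolourings cannot dissolve.

Finally, Theorem~\ref{th:hard} is a worst-case result. It does not address whether sampling colourings of $G(n,d/n)$ is hard below the non-reconstruction threshold.

\end{document}
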